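\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\qed}{\hfill\rule{7pt}{7pt}\medskip}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Qlb}{\bar{\mathbb Q}_\ell}
\newcommand{\cF}{{\cal F}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cJ}{{\cal J}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\LT}{{\rm LT}}
\newcommand{\Sw}{{\rm Sw}}
\newcommand{\gr}{{\rm gr}}
\newcommand{\rk}{{\rm rank}\,}

\begin{document}
\title{A log trace formula for arbitrary correspondences on open varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
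We compute the trace of an algebraic correspondence on the compactly supported cohomology of a smooth $\ell$-adic sheaf on a smooth variety as the degree of an explicit $0$-cycle class. The ramification of the sheaf is arbitrary, and the correspondence is subject only to the properness needed to define the trace. The Lefschetz trace formula and the Grothendieck--Ogg--Shafarevich formula of Kato and Saito are special cases.
\end{abstract}

Let $U$ be a connected smooth variety of dimension $d$ over an algebraically closed field $k$, and let $\ell$ be a prime invertible in $k$. A closed subscheme $\Gamma\subset U\times U$ of pure dimension $d$ acts on $H^*_c(U,\Q_\ell)$ as soon as its second projection is proper. Suppose first that $U$ is the complement of a simple normal crossing divisor $\bigcup_{i\in I}D_i$ in a proper smooth variety $X$. Let $Y\to X\times X$ be obtained by blowing up all the $D_i\times D_i$, and let $P_i$ and $Q_i$ be the proper transforms of $D_i\times X$ and $X\times D_i$. Kato and Saito \cite[Theorem 2.3.4]{KS} prove
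\begin{equation}
\Tr(\Gamma^*:H^*_c(U,\Q_\ell))=\deg(\overline\Gamma,\Delta^{\log}_X)_Y
\label{eqKS}
\end{equation}
under the hypothesis that the closure $\overline\Gamma\subset Y$ satisfies
\begin{equation}
\overline\Gamma\cap\textstyle\bigcup_iP_i\subset\bigcup_iQ_i.
\label{eqhyp}
\end{equation}
They observe that (\ref{eqKS}) is false in general, already for the affine line. By applying it to alterations of a Galois covering, they obtain
\begin{equation}
\chi_c(U,\cF)=\rk\cF\cdot\chi_c(U,\Q_\ell)-\deg\Sw(\cF)
\label{eqGOS}
\end{equation}
for every smooth $U$ and every smooth $\ell$-adic sheaf $\cF$. Thus the first formula restricts both the sheaf and the correspondence, and the second concerns only the identity correspondence. We prove a formula with neither restriction.

We first remove the hypothesis (\ref{eqhyp}). On a suitable compactification $T$ of $\Gamma$ over $Y$, each $P_i$ is a sum $\sum_jP_{ij}$ of Cartier divisors, where $P_{ij}$ is supported on $P_i\cap pr_2^{-1}(D_j)$. For $K\subset I$, put $D_K=\bigcap_{i\in K}D_i$. The principal minor of the matrix $(P_{ij})$ indexed by $K$ cuts out a cycle class on $T$ lying over the log blow-up $Y_K$ of $D_K\times D_K$. We prove, for every $\Gamma$,
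\begin{equation}
\Tr(\Gamma^*:H^*_c(U,\Q_\ell))=
\sum_{K\subset I}(-1)^{|K|}
\deg\Bigl(\det(P_{ij})_{i,j\in K}\cdot[T],\ \Delta^{\log}_{D_K}\Bigr)_{Y_K}.
\label{eqA}
\end{equation}
The alternating sum of $0$-cycle classes on the right has integer coefficients and is independent of all choices (Proposition \ref{prdet} and Corollary \ref{corlog}). Its degree on each connected component of the fixed locus in $X$ is the Lefschetz--Verdier local term (Theorem \ref{thmA}). The term $K=\emptyset$ is that of (\ref{eqKS}), and under (\ref{eqhyp}) the other terms have empty support. It also follows that (\ref{eqKS}) holds under a weaker hypothesis than (\ref{eqhyp}): it can fail only if there is a valuation whose vector of orders along the $D_i$ is multiplied by a scalar $t>1$ under $\Gamma$ (Proposition \ref{prLS}).

Now let $U$ be any connected smooth variety, $\cF$ any smooth $\Qlb$-sheaf on $U$, and $u:pr_2^*\cF\to pr_1^*\cF$ any morphism on $\Gamma$. Our main result (Theorems \ref{thmB} and \ref{thmC}) gives a canonical $0$-cycle class $L([\Gamma],u)$, with coefficients in $\Qlb$, on the fixed locus in any compactification of $U$. It computes all the local terms, so that
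\begin{equation}
\Tr(u^*:H^*_c(U,\cF))=\deg L([\Gamma],u).
\label{eqB}
\end{equation}
The class is given by the finite formula (\ref{eqgen}): on an alteration where $\cF$ becomes tame, the intersections in (\ref{eqA}) are weighted by traces of $u$ composed with local monodromy. The monodromy of $\cF$ may be infinite, the projections of $\Gamma$ need not be quasi-finite, and resolution of singularities is not assumed. For the identity correspondence, the boundary part of the class is the negative of the naive Swan class of \cite{KS}, and (\ref{eqB}) becomes (\ref{eqGOS}) (Proposition \ref{prSw}).

Apart from \cite{KS}, the closest earlier result is that of Bloch and Esnault \cite[Theorem 3.9]{BE}. They express the trace on $H^*_c(U,\Q_\ell)$ as an alternating sum over the strata when the closure of $\Gamma$ meets every $D_K\times X$ properly and inside $D_K\times D_K$. In that case our matrix can be taken diagonal. For $X$ projective they also prove, for every $\Gamma$, that the global trace is an integer independent of $\ell$. For sheaves and correspondences of motivic origin, local terms are known to come from $0$-cycle classes with denominators, by Olsson \cite{Ol}, Cisinski \cite{Ci} and Jin and Yang \cite{JY}. These classes are defined by the six operations. We compute them for the constant sheaf on $U$, and we use them to prove independence of the alteration.

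Local terms have been computed for contracting correspondences \cite{Fj}, \cite{Va}, \cite{J2} and for transversal ones \cite{Va2}. Over the complex numbers they are known for weakly hyperbolic correspondences \cite{GM}; see also \cite{Sh} for holomorphic maps with $f^*D_i=D_i$. The characteristic cycle \cite{Sa} computes the trace class of the identity correspondence \cite{YZ}, \cite{SXY}.

Several ideas below come from topology. The proof of (\ref{eqA}) combines the Mayer--Vietoris argument of \cite{BE} with simplicial approximation, as in Hopf's trace formula. Proposition \ref{prLS} is modelled on the Leray--Schauder boundary condition, and its proof on Sperner's labelling. Coefficients are treated through the fixed point classes of Nielsen and Reidemeister, which Grothendieck used for curves in \cite[XII]{SGA5}. The log blow-up and the use of alterations follow \cite{KS}.

In Section 1, we study the right hand side of (\ref{eqA}) by intersection theory. In Section 2, we identify it with the local terms. In Section 3, we introduce coefficients, prove (\ref{eqB}) and recover the Swan class.

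\tableofcontents

\bigskip
\noindent{\Large\bf Notation}
\medskip

The field $k$ is algebraically closed, of characteristic $p\ge0$. This costs nothing for the traces, which are geometric. Apart from henselizations, schemes are separated and of finite type over $k$. The trace on $H^*_c$ is the alternating sum of the traces. For a family of divisors $(M_i)$, we write $M_K=\bigcap_{i\in K}M_i$, and $M_K\cdot\alpha$ denotes the successive intersection of a cycle class $\alpha$ with the $M_i$, $i\in K$. Intersections with divisors and Gysin maps are the refined ones of \cite{Fu}.

\section{Intersection with the diagonals of the strata}

In \S1.1, we compare the ordinary and the log diagonals. In \S1.2, we define the class that appears in (\ref{eqA}). In \S1.3, we give a criterion for the vanishing of the terms with $K\ne\emptyset$.

\subsection{Log diagonals}

A {\it normal crossing pair} $(X,D)$ consists of a proper smooth scheme $X$ of pure dimension $d$ and a finite family $(D_i)_{i\in I}$ of effective divisors such that each $D_K$ is empty or smooth of pure codimension $|K|$. The $D_i$ need not be connected. We put $U=X\setminus\bigcup_iD_i$. We fix such a pair in this section.

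Let $Y$ be the fiber product over $X\times X$ of the blow-ups at the $D_i\times D_i$. It is smooth \cite[Lemma 1.1.4]{KS}. If $E_i$ denotes the exceptional divisor, we have
$$pr_1^*D_i=P_i+E_i,\qquad pr_2^*D_i=Q_i+E_i,\qquad P_i\cap Q_i=\emptyset.$$
The subscheme $Y_K=P_K\cap E_K$ is the log blow-up of $D_K\times D_K$ for the divisors $(D_i\cap D_K)_{i\notin K}$. As a set, it is $P_K\cap pr_2^{-1}(D_K)$. Its log diagonal $\Delta^{\log}_{D_K}\simeq D_K$ lies in $P_i$ for $i\in K$, and it meets neither the other $P_i$ nor any $Q_i$.

Let $\delta_K$ be the Gysin map of the diagonal $D_K\to D_K\times D_K$, and let $\lambda_K$ be that of the log diagonal $D_K\to Y_K$. They apply to cycle classes on a proper scheme $S$ over $D_K\times D_K$, or over $Y_K$. We usually push their values forward to a closed subset of $X$ containing all the points $x$ such that $(x,x)$ is in the image of $S$.

\begin{lm}\label{lmdiag}
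Let $\alpha$ be a cycle class on a proper scheme $S$.

1. If $i\notin K$ and $S$ is a scheme over $D_K\times D_{K\cup\{i\}}$, then
$$\delta_K(\alpha)=\delta_{K\cup\{i\}}(pr_1^*D_i\cdot\alpha).$$

2. If $S$ is a scheme over $Y_K$, then
$$\lambda_K(\alpha)=\sum_{L\supset K}(-1)^{|L\setminus K|}\delta_L(E_{L\setminus K}\cdot\alpha).$$
\end{lm}

\pf
1. Put $L=K\cup\{i\}$. The diagonal of $D_K$ meets $D_K\times D_L$ transversally along the diagonal copy of $D_L$. Hence $\delta_K(\alpha)$ is given by the Gysin map of the composite $D_L\to D_L\times D_L\to D_K\times D_L$, and the assertion follows from \cite[Theorem 6.5]{Fu}.

2. Replacing $X$ by $D_K$, we may assume $K=\emptyset$. Put $S_L=E_L\times_{D_L\times D_L}D_L$. Near a point $(x,x)$, the map $Y\to X\times X$ is \'etale locally a product of $d$ maps. For each $D_i\ni x$ there is a factor equal to the blow-up of ${\mathbf A}^2$ at the origin, and the other factors are the identity of ${\mathbf A}^2$. In the blown-up plane, the inverse image of the diagonal is the divisor $\Delta^{\log}+E$. So $S_L$ is locally the product of $E$ for $i\in L$, of $\Delta^{\log}+E$ for the other $D_i\ni x$, and of diagonals.

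Therefore $S_L\to E_L$ is a regular immersion of codimension $d-|L|$, and $\delta_L(E_L\cdot\alpha)$ is the intersection product of $\alpha$ with $[S_L]$ over the smooth scheme $Y$. The same description gives $\sum_L(-1)^{|L|}[S_L]=[\Delta_X^{\log}]$.
\qed

\subsection{Determinants of divisors}

A {\it correspondence} is a scheme $\Gamma$ with a morphism $(f,g):\Gamma\to U\times U$ such that $g$ is proper. Its {\it fixed locus} $\Phi\subset X$ is the set of $x$ such that $(x,x)$ lies in the closure of the image of $\Gamma$.

A {\it model} of $\Gamma$ is a proper scheme $T$ containing $\Gamma$ as a schematically dense open subscheme, such that $(f,g)$ extends to $T\to X\times X$. Since $g$ is proper on $\Gamma$, we have $\Gamma=g^{-1}(U)$. Thus $f^*D_i$ and $g^*D_i$ are Cartier divisors on $T$ supported on $T\setminus\Gamma=\bigcup_jg^{-1}(D_j)$. Any two models are dominated by a third. The blow-up of a model with center in $T\setminus\Gamma$ is a model, and below we blow up only such centers.

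\begin{df}
Let $(M_i)_{i\in I}$ be Cartier divisors on $T$ supported on $T\setminus\Gamma$. A splitting of this family is a matrix $(M_{ij})_{i,j\in I}$ of Cartier divisors such that $M_i=\sum_jM_{ij}$ and $|M_{ij}|\subset|M_i|\cap g^{-1}(D_j)$.
\end{df}

Splittings exist after a blow-up, by the following lemma.

\begin{lm}\label{lmsplit}
Let $I'\subset I$, and let $M$ be a Cartier divisor on $T$ supported on $\bigcup_{j\in I'}g^{-1}(D_j)$. After blowing up $T$, we can write $M=\sum_{j\in I'}M_j$ with $|M_j|\subset|M|\cap g^{-1}(D_j)$.
\end{lm}

\pf
For $N$ large, we have $\pm M\le N\sum_{j\in I'}g^*D_j$. Two divisors $M,M'$ supported on $T\setminus\Gamma$ have a minimum $M\wedge M'$ on a blow-up, locally equal to one of them. Indeed, we may add a common divisor to make both effective, and then blow up their intersection.

Since $M=(M-M\wedge0)+M\wedge0$, we may assume that $M$ is effective. Choose $j\in I'$ and put $M_j=M\wedge Ng^*D_j$. The effective divisor $M-M_j$ is bounded by $M$ and by $N\sum_{j'\in I'\setminus\{j\}}g^*D_{j'}$. We conclude by induction on $|I'|$.
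\qed

\begin{pr}\label{prdet}
Let $\gamma\in CH_d(\Gamma)$. Choose a model $T$, a lifting $\bar\gamma\in CH_d(T)$ of $\gamma$ and a splitting $(A_{ij})$ of $(f^*D_i)$. Then the class
\begin{equation}
L(\gamma)=\sum_{K\subset I}(-1)^{|K|}\,\delta_K\bigl(\det(A_{ij})_{i,j\in K}\cdot\bar\gamma\bigr)\ \in CH_0(\Phi)
\label{eqL}
\end{equation}
is independent of these choices. It is compatible with proper push-forward of correspondences. Its image in $CH_0(\Phi)_\Q$ may also be computed with a splitting by $\Q$-Cartier divisors.
\end{pr}

Each monomial of the determinant yields a class on $f^{-1}(D_K)\cap g^{-1}(D_K)$, so the formula makes sense.

\medskip
\pf
Let $\xi_i,\theta_i$ $(i\in I)$ be the generators of an exterior algebra. Let $\xi_K,\theta_L$ denote their products for some order of $I$, and put
$${\cal C}=\bigoplus_{K,L\subset I}CH_*\bigl(g^{-1}(D_K)\cap f^{-1}(D_L)\bigr)\cdot\xi_K\theta_L.$$
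Let $\mu=\xi_K\theta_L$, and let $M$ be a Cartier divisor supported on $g^{-1}(D_K)\cap f^{-1}(D_L)$. Intersection with $M$ and left multiplication by $\mu$ define an operator $M\mu$ on ${\cal C}$. These operators commute in the graded sense \cite[\S2.4]{Fu}. Let $\partial$ be the operator $\sum_j\partial/\partial\xi_j$, combined with push-forward to the larger supports. Its graded commutator with $M\mu$ is $M\,\partial\mu$. Put
$$\nabla=\partial+\sum_if^*D_i\,\theta_i,\qquad
\Pi=\prod_i\Bigl(1-\sum_jA_{ij}\,\xi_j\theta_i\Bigr).$$
The factors of $\Pi$ commute with each other. The commutator of $\partial$ with the $i$-th factor is $-f^*D_i\,\theta_i$. Since $\theta_i^2=0$, we obtain $\nabla\Pi=\Pi\partial$.

Define ${\rm tr}:{\cal C}\to CH_*(\Phi)$ by ${\rm tr}(\alpha\prod_{j\in K}\xi_j\theta_j)=\delta_K(\alpha)$, and by $0$ on the summands with $K\ne L$. The right hand side of (\ref{eqL}) is ${\rm tr}(\Pi\bar\gamma)$. The map ${\rm tr}\circ\nabla$ can be non-zero only on the summands consisting of elements $\alpha\,\xi_i\prod_{j\in K}\xi_j\theta_j$ with $i\notin K$. Its value there is $\delta_K(\alpha)-\delta_{K\cup\{i\}}(f^*D_i\cdot\alpha)$, which is $0$ by Lemma \ref{lmdiag}.1. Hence
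\begin{equation}
{\rm tr}\circ\Pi\circ\partial=0.
\label{eqzero}
\end{equation}

The kernel of $CH_d(T)\to CH_d(\Gamma)$ is generated by the images of classes $\alpha$ on the $g^{-1}(D_j)$. Such an image is $\partial(\alpha\xi_j)$. So (\ref{eqzero}) gives the independence of $\bar\gamma$. By the projection formula, (\ref{eqL}) is then unchanged when the splitting is pulled back to a larger model, and it is compatible with proper push-forward.

It remains to compare two splittings on the same model. By Lemma \ref{lmsplit}, after a blow-up we can pass from one to the other by moves
$$(A_{ij},A_{ij'})\longmapsto(A_{ij}-M,\ A_{ij'}+M),\qquad
|M|\subset f^{-1}(D_i)\cap g^{-1}(D_j\cap D_{j'}).$$
Indeed, the differences of the entries in a given row have sum $0$. So the difference in the first column is supported on the union of the $g^{-1}(D_j)$ for the remaining columns, and can be distributed among them. We then repeat this with the second column, and so on.

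A move multiplies $\Pi$ by $1-M(\xi_{j'}-\xi_j)\theta_i$. Since $M(\xi_{j'}-\xi_j)\theta_i\bar\gamma=\partial(M\xi_j\xi_{j'}\theta_i\bar\gamma)$, it does not change ${\rm tr}(\Pi\bar\gamma)$, by (\ref{eqzero}). The argument for $\Q$-Cartier divisors is the same.
\qed

\begin{cor}\label{corlog}
Assume that $T\to X\times X$ factors through $Y$, and let $(P_{ij})$ be a splitting of the pull-back of $(P_i)$. Then
\begin{equation}
L(\gamma)=\sum_{K\subset I}(-1)^{|K|}\,\lambda_K\bigl(\det(P_{ij})_{i,j\in K}\cdot\bar\gamma\bigr).
\label{eqLlog}
\end{equation}
\end{cor}

\pf
Adding $E_i$ to each diagonal entry $P_{ii}$ gives a splitting $(A_{ij})$ of $(f^*D_i)$. We have
$$\det(A_{ij})_{i,j\in L}=\sum_{K\subset L}E_{L\setminus K}\cdot\det(P_{ij})_{i,j\in K}.$$
Now apply Lemma \ref{lmdiag}.2.
\qed

The formula takes a numerical form on an alteration of $\Gamma$. By a {\it smooth model} of a correspondence $W$, we mean a connected smooth model $Z$ of dimension $d$, mapping to $Y$, such that $Z\setminus W$ is a simple normal crossing divisor. By \cite{dJ}, the group $CH_d(\Gamma)_\Q$ is spanned by the images of the classes $[W]$, for proper maps $W\to\Gamma$ such that $W$ has a smooth model.

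Let $(B_\alpha)_{\alpha\in J}$ be the irreducible components of $Z\setminus W$, and write the pull-back of $P_i$ as $\sum_\alpha c_{i\alpha}B_\alpha$. A {\it labelling} is a map $\varphi:J\to I$ such that $g(B_\alpha)\subset D_{\varphi(\alpha)}$. For $\sigma\subset J$, put
$$c(\sigma)=\det(c_{\varphi(\alpha),\beta})_{\alpha,\beta\in\sigma},\qquad c(\emptyset)=1.$$
If $c(\sigma)\ne0$, then $\varphi$ is injective on $\sigma$ and $B_\sigma$ maps to $Y_{\varphi(\sigma)}$. Take the splitting $P_{ij}=\sum_{\varphi(\alpha)=j}c_{i\alpha}B_\alpha$ in (\ref{eqLlog}) and expand the determinants by linearity in the columns. We get
\begin{equation}
L([W])=\sum_{\sigma\subset J,\ c(\sigma)\ne0}(-1)^{|\sigma|}\,c(\sigma)\,\lambda_{\varphi(\sigma)}[B_\sigma].
\label{eqsm}
\end{equation}

\subsection{Vanishing of the correction terms}

Let $v$ be a real valuation, trivial on $k$, of an extension field $k'$ of $k$. A point $y\in U(k')$ extends to a map from the spectrum of the valuation ring to $X$. Let $v(y)\in\R_{\ge0}^I$ be the vector of valuations of local equations of the $D_i$. We say that $\Gamma$ has an {\it expanding valuation} if, for some $v$ and some $w\in\Gamma(k')$, we have
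$$v(f(w))=t\cdot v(g(w))\ne0\qquad\text{with a real number }t>1.$$
The center of $v$ on $Y$ then lies on some $P_i$ and on no $Q_i$. So (\ref{eqhyp}) excludes expanding valuations.

\begin{pr}\label{prLS}
Let $\Gamma$ be a correspondence of pure dimension $d$ with no expanding valuation, and let $T$ be a model mapping to $Y$. Then $L([\Gamma])=\lambda_\emptyset[T]$ in $CH_0(\Phi)_\Q$.
\end{pr}

\pf
We may assume that $T=Z$ is a smooth model. If $B_\sigma\ne\emptyset$, a vector $x\in\R_{\ge0}^\sigma$ defines a monomial valuation at a generic point of $B_\sigma$. Let $a(x),b(x)\in\R_{\ge0}^I$ be its values on $(f^*D_i)$ and on $(g^*D_i)$. They are linear in $x$, and $b(x)\ne0$ for $x\ne0$.

Call $\sigma$ {\it relevant} if $a-b$ is injective on $\R^\sigma$ and $a\ge b$ on $\R_{\ge0}^\sigma$. For relevant $\sigma$ and $x\in\R^\sigma_{\ge0}\setminus\{0\}$, put
$$e(x)=\frac{a(x)-b(x)}{|a(x)-b(x)|}-\frac{b(x)}{|b(x)|},$$
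where $|\ |$ is the sum of the coordinates. The coordinates of $e(x)$ have sum $0$, and $e(x)\ne0$ by hypothesis. By compactness, there is an $\varepsilon>0$ such that $\min_ie_i(x)\le-\varepsilon$ for all such $x$.

Fix a large integer $N$. Take an alteration $Z'\to Z$ by a smooth model on which the ideals ${\cal O}(-mB_\alpha)+{\cal O}(-nB_\beta)$, $1\le m,n\le N$, become invertible. For a boundary component $B'_{\alpha'}$ of $Z'$, let $x_{\alpha'}\ne0$ be the vector of its multiplicities in the pull-backs of the $B_\alpha$. If two components meet, no linear form $mx_\alpha-nx_\beta$ with $m,n\le N$ is positive on one of their vectors and negative on the other. So their directions become uniformly close as $N$ grows. We choose $N$ such that the coordinates of $e$ differ by less than $\varepsilon$ at any two such vectors in a common relevant cone.

If the support of $x_{\alpha'}$ is relevant, let $\varphi(\alpha')$ be an index $i$ minimizing $e_i(x_{\alpha'})$. Then $b_i(x_{\alpha'})>0$, so this extends to a labelling of $Z'$. We show that every term of (\ref{eqsm}) for $Z'$ with $\sigma'\ne\emptyset$ vanishes.

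Suppose that $c(\sigma')\lambda_K[S]\ne0$, where $K=\varphi(\sigma')$ and $S$ is a component of $B'_{\sigma'}$. Let $\sigma$ be the union of the supports of the $x_{\alpha'}$, $\alpha'\in\sigma'$. Then $S$ maps to $B_\sigma$, and some point of $B_\sigma$ maps to $\Delta^{\log}_{D_K}$. This point lies over no $Q_i$, and over no $P_i$ with $i\notin K$. Hence $a\ge b$ on $\R_{\ge0}^\sigma$, and $a_i=b_i$ there for $i\notin K$.

The push-forward of $[S]$ to $B_\sigma$ is non-zero, so $|\sigma|\le|\sigma'|$. Since $c(\sigma')\ne0$, the vectors $(a-b)(x_{\alpha'})$, $\alpha'\in\sigma'$, are linearly independent. Thus $\sigma$ is relevant. Let $x$ be one of these $x_{\alpha'}$. By the choice of $N$ and $\varphi$, we have $e_i(x)<0$ for all $i\in K$. For $i\notin K$, we have $e_i(x)\le0$. This contradicts $\sum_ie_i(x)=0$.
\qed

\begin{ex}\rm
1. Let $d=1$. For $z\in Z\setminus W$ with $f(z)=g(z)=x$, let $a_z$ and $b_z$ be the multiplicities of $z$ in $f^*x$ and $g^*x$. Then (\ref{eqsm}) reads
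$$L([W])=\lambda_\emptyset[Z]-\sum_z\max(a_z-b_z,0)\,[g(z)].$$
So for curves the hypothesis of Proposition \ref{prLS} is also necessary. For $f(y)=y^n$ and $g(y)=y$ on ${\mathbf A}^1$, which is the counterexample in \cite[Remark 2.3.5]{KS}, the degree is $n-(n-1)=1$.

2. Let $U={\mathbb G}_m^2\subset({\mathbf P}^1)^2$, $g={\rm id}$ and $f(y_1,y_2)=(y_1^2y_2,y_1y_2)$. The trace is $\det\bigl(1-\bigl(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\bigr)\bigr)=-1$. The term $K=\emptyset$ is the class of the point $(1,1)$. The other terms are supported at $(0,0)$ and $(\infty,\infty)$. Near $(0,0)$, put $H_i={\rm div}\,y_i$. Then $P_1=H_1+H_2$ and $P_2=H_1$, and the contribution is $\det\bigl(\begin{smallmatrix}H_1&H_2\\H_1&0\end{smallmatrix}\bigr)=-H_1H_2$. The same holds at $(\infty,\infty)$, and the total degree is $1-1-1$. Here the whole correction comes from the off-diagonal entries.
\end{ex}

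\section{The trace formula with constant coefficients}

In \S2.1, we recall local terms in a form adapted to alterations. In \S2.2, we prove (\ref{eqA}).

\subsection{Local terms}

In this subsection, $U$ is connected and smooth of dimension $d$, and $j:U\to X$ is any open immersion into a proper integral scheme. Correspondences and their fixed loci are defined as in \S1.2. Let $C\subset X\times X$ be a closed subset such that $C^\circ=C\cap(X\times U)$ is contained in $U\times U$, and put $\Phi=\Delta^{-1}(C)$. The closure of the image of a correspondence is such a subset.

Let $\Lambda$ be the ring of integers in a finite extension of $\Q_\ell$, or a finite quotient of it. Let $\cH$ be a smooth sheaf of free $\Lambda$-modules on $U\times U$ such that $\cH/\ell$ is trivialized by $V\times V$, for some finite \'etale Galois covering $V\to U$ with group $G$. Put
$$\tilde\cH=R(1\times j)_*(j\times1)_!\cH.$$
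This complex vanishes on $(X\setminus U)\times X$. Indeed, for an external product $\cF_1\boxtimes\cF_2$, it equals $j_!\cF_1\boxtimes Rj_*\cF_2$ by the K\"unneth formula. In general we may reduce modulo $\ell$. A finite ${\mathbb F}_\ell[G\times G]$-module has a right resolution by free modules, and these correspond to sums of external products.

Thus $\Delta^*\tilde\cH=j_!\Delta^*\cH$. For a morphism $\theta:\Delta^*\cH\to\Lambda$, we define $\LT(\ ,\theta)$ to be the composite
\begin{equation}
\begin{split}
H^{2d}_{C^\circ}(U\times U,\cH(d))&=H^{2d}_C(X\times X,\tilde\cH(d))\\
&\xrightarrow{\ \theta\circ\Delta^*\ }H^{2d}_\Phi(X,j_!\Lambda(d))
\longrightarrow H^0_\Phi(X,K_X)=\Lambda^{\pi_0(\Phi)},
\end{split}
\label{eqLT}
\end{equation}
where $K_X$ is the dualizing complex. It is functorial in $(\cH,\theta)$ and commutes with reduction of $\Lambda$.

Let $\Gamma$ be a correspondence with image in $C$, let $\gamma\in CH_d(\Gamma)$, and let $s$ be a section of $\cH$ over $\Gamma$. We multiply the cycle class of $\gamma$ by $s$ and push it forward. This gives a class $[\gamma,s]$ in the source of (\ref{eqLT}).

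In particular, take $\cH={\cal H}om(pr_2^*\cF,pr_1^*\cF)$ for a smooth sheaf $\cF$, and a section $u:g^*\cF\to f^*\cF$. Then $[\gamma,u]$ is a cohomological correspondence on $j_!\cF$. It acts on $H^*_c(U,\cF)$ by $f_*\circ u\circ g^*$, where $f_*$ is integration along $\gamma$. We denote this endomorphism by $(\gamma,u)^*$. Here $\tilde\cH(d)[2d]$ is the external product of $j_!\cF$ with its dual, and (\ref{eqLT}) is the definition of the Verdier trace. So the components of
$$\LT(\gamma,u)=\LT([\gamma,u],\Tr)$$
are the local terms, and the Lefschetz--Verdier formula \cite[III 4.7]{SGA5} says that their sum is $\Tr((\gamma,u)^*:H^*_c(U,\cF))$. We pass to $\Qlb$-sheaves by choosing lattices.

We also use constructible motives with rational coefficients, through the following facts.

\begin{itemize}
\item[(M1)] They form stable $\infty$-categories with the six operations, localization, purity and Verdier duality \cite{CD1}, \cite{Ci}. The K\"unneth formulas for direct images and for ${\cal H}om$ hold over $k$ \cite[\S2]{JY}.
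\item[(M2)] For $S$ smooth and $m\le0$, the group $H^n(S,\Q(m))$ is $\Q^{\pi_0(S)}$ if $m=n=0$ and is $0$ otherwise \cite{CD1}.
\item[(M3)] For any $S$, we have $H^{-2m}(S,K_S(-m))=CH_m(S)_\Q$, compatibly with proper push-forward and refined Gysin maps \cite{J1}.
\item[(M4)] The $\ell$-adic realization commutes with the six operations and induces the cycle class map \cite{CD2}.
\item[(M5)] The Verdier trace is additive for a cohomological correspondence on a cofiber sequence \cite[Theorem 3.2.20]{Ci}, \cite[\S4]{JY}. Hence, for a correspondence on a finitely filtered object, it is the sum of the traces on the graded pieces.
\end{itemize}

By (M1) and (M3), the construction (\ref{eqLT}) applies to the motive $\cH=\Q$ with $\theta={\rm id}$. It gives the motivic Verdier trace $\LT^{\rm mot}(\gamma)\in CH_0(\Phi)_\Q$. By (M4), the degrees of this class on the components of $\Phi$ are the local terms for $\cF=\Q_\ell$ and $u=1$.

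From now on, an {\it alteration} of $X$ is a proper, surjective and generically finite map $h:X'\to X$ such that $X'$ is integral and $U'=h^{-1}(U)$ is smooth. We then write $\Gamma'=\Gamma\times_{U\times U}(U'\times U')$ and $\gamma'=(h\times h)^!\gamma\in CH_d(\Gamma')$.

\begin{lm}\label{lmalt}
For an alteration $h$, we have $h_*\LT([\gamma',s],h^*\theta)=\deg h\cdot\LT([\gamma,s],\theta)$ and $h_*\LT^{\rm mot}(\gamma')=\deg h\cdot\LT^{\rm mot}(\gamma)$.
\end{lm}

\pf
We have $[\gamma',s]=(h\times h)^*[\gamma,s]$. The base change map from $(h\times h)^*\tilde\cH$ to the corresponding complex on $X'\times X'$ shows that (\ref{eqLT}), without its last arrow, commutes with pull-back by $h$. The last arrow commutes with push-forward, where the push-forward on its source is induced by the trace map $Rh_*\Lambda\to\Lambda$ on $U$. Finally, the composite $\Lambda\to Rh_*\Lambda\to\Lambda$ is multiplication by $\deg h$. The motivic case is identical.
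\qed

\subsection{Computation of the local terms}

\begin{thm}\label{thmA}
Let $(X,D)$ be a connected normal crossing pair, $\Gamma$ a correspondence on $U$ and $\gamma\in CH_d(\Gamma)$. Then $\LT^{\rm mot}(\gamma)$ is the image of $L(\gamma)$ in $CH_0(\Phi)_\Q$.

Consequently, the local term of $\gamma$ on $j_!\Q_\ell$ at a connected component of $\Phi$ is the degree of $L(\gamma)$ on that component. It is an integer independent of $\ell$, and the formula {\rm(\ref{eqA})} holds.
\end{thm}

\pf
Both sides are linear and compatible with proper push-forward of correspondences. So we may assume $\gamma=[W]$, where $W$ has a smooth model $j_Z:W\to Z$. Choose a labelling $\varphi$, and order $I$ and $J$ so that $\varphi$ is non-decreasing. Write $f^*D_i=\sum_\alpha a_{i\alpha}B_\alpha$. For $|K|=|\sigma|$, let $a_{K,\sigma}$ be the corresponding minor of $(a_{i\alpha})$. For the splitting $A_{ij}=\sum_{\varphi(\alpha)=j}a_{i\alpha}B_\alpha$, the definition (\ref{eqL}) becomes
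\begin{equation}
L([W])=\sum_K(-1)^{|K|}\sum_{\varphi:\sigma\simeq K}\delta_K(a_{K,\sigma}[B_\sigma]).
\label{eqminor}
\end{equation}
The inner sum is over the $\sigma$ that $\varphi$ maps bijectively to $K$.

We work with motives. Put $\cJ_X=j_!\Q$ and $\cJ_Z=j_{Z!}\Q$. The class $\LT^{\rm mot}([W])$ is the image in $\Phi$ of the Verdier trace of the cohomological correspondence
\begin{equation}
g^*\cJ_X\simeq\cJ_Z\longrightarrow f^!\cJ_X
\label{eqcc}
\end{equation}
that extends the cycle class $\Q\to f^!\Q$ on $W$. A map out of $\cJ_Z$ is determined by its restriction to $W$. Hence the second arrow is, up to the twist $(d)[2d]$, the Verdier dual of the base change map $\beta:f^*j_*\Q\to j_{Z*}\Q$.

We have $\cJ_X=\bigotimes_i{\rm fib}(\Q_X\to\Q_{D_i})$. Filter the $i$-th factor by ${\rm Fil}^1=\Q_{D_i}[-1]$ and ${\rm Fil}^2=0$. The tensor product filtration has
$$\gr^r\cJ_X=\bigoplus_{|K|=r}\Q_{D_K}[-r].$$
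We filter $\cJ_Z$ in the same way, and we lift both arrows of (\ref{eqcc}) to filtered maps.

We begin with the first arrow. For $i\in I$, let $B^i\subset g^{-1}(D_i)$ be the union of the $B_\alpha$ with $\varphi(\alpha)=i$. The tensor product of the factors of $\cJ_Z$ with label $i$ is ${\rm fib}(\Q_Z\to\Q_{B^i})$, and its ${\rm Fil}^1$ is $\Q_{B^i}[-1]$. So the restriction $g^*\Q_{D_i}\to\Q_{B^i}$ defines a filtered map to it from the $i$-th factor of $g^*\cJ_X$. The tensor product over $i$ is a filtered lifting of the first arrow. On the graded pieces, its component $g^*\Q_{D_K}\to\Q_{B_\sigma}$ is the restriction if $\varphi:\sigma\simeq K$, and is $0$ otherwise.

We turn to $\beta$. By purity, the dual increasing filtration of $j_*\Q={\cal H}om(\cJ_X,\Q)$ has $\gr_r=\bigoplus_{|K|=r}\Q_{D_K}(-r)[-r]$, and likewise on $Z$. For $|K|=r$ and $|\sigma|=s$, we have
$${\rm Hom}\bigl(f^*\Q_{D_K}(-r),\Q_{B_\sigma}(-s)[n]\bigr)=H^n_{B_\sigma\cap f^{-1}(D_K)}(B_\sigma,\Q(r-s)).$$
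If $s>r$, this vanishes for all $n$, by (M2) and localization. So $\beta$ lifts uniquely to a filtered map. The case $s=r$, $n=0$ shows that the $(K,\sigma)$-component of $\gr_r\beta$ is a locally constant $\Q$-valued function on $B_\sigma$. We may therefore compute it in the $\ell$-adic realization.

There the filtration is the canonical one, and $\gr_r\beta$ is the map $f^*R^rj_*\Q_\ell\to R^rj_{Z*}\Q_\ell$. The sheaf $R^1j_*\Q_\ell(1)$ has as local basis the Kummer classes of equations of the $D_i$, and $R^rj_*\Q_\ell=\bigwedge^rR^1j_*\Q_\ell$. The resulting isomorphism $R^rj_*\Q_\ell\simeq\bigoplus_K\Q_{\ell,D_K}(-r)$ and the one given by the filtration both commute with smooth pull-back. So they differ by a non-zero constant, computed on ${\mathbf A}^r$ and depending only on $r$. This constant is the same for $X$ and $Z$, and cancels. On $R^1$ the map has the matrix $(a_{i\alpha})$. Hence the $(K,\sigma)$-component of $\gr_r\beta$ is $a_{K,\sigma}$.

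Dualizing, we obtain a filtered lifting of (\ref{eqcc}). Its $(K,K)$-component $g^*\Q_{D_K}\to f^!\Q_{D_K}$ on the graded pieces is the class of the cycle $\sum_{\varphi:\sigma\simeq K}a_{K,\sigma}[B_\sigma]$. The Verdier trace of a cycle acting on the constant motive of the smooth scheme $D_K$ is its pull-back $\delta_K$ to the diagonal. The shift $[-r]$ contributes the sign $(-1)^r$. By (M5), the trace of (\ref{eqcc}) is therefore (\ref{eqminor}).

The other assertions follow from (M4), the Lefschetz--Verdier formula and Corollary \ref{corlog}.
\qed

\section{The trace formula for a smooth sheaf}

In \S3.1, we define classes weighted by a locally constant function on the set of fixed point classes. In \S3.2, we compute them in the tame case. The computation shows that only finitely many fixed point classes contribute, and this allows us to treat infinite monodromy in \S3.3. In \S3.4, we compare the result with the Swan class.

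We keep the notation $U\subset X$, $\Gamma$, $\gamma$ of \S2.1, and $\Phi$ is the fixed locus of $\Gamma$.

\subsection{Fixed point classes}

Let $G$ be a finite group and $V\to U$ a $G$-torsor. Put $\Gamma_V=\Gamma\times_{U\times U}(V\times V)$, and let $R(\Gamma,V)$ be the quotient of $\pi_0(\Gamma_V)$ by the diagonal action of $G$. For a torsor $V$ under a profinite group $G$, we put $R=R(\Gamma,V)=\varprojlim_HR(\Gamma,V/H)$, where $H$ runs through the open normal subgroups.

A point $w\in\Gamma(k)$ with $f(w)=g(w)$ defines an element of $R$, namely the class of $(w,v,v)$ for any $v$ over $f(w)$. We call such elements {\it interior}. They are finite in number, since the class is constant on each connected component of the scheme of fixed points in $\Gamma$.

Suppose that a smooth $\Qlb$-sheaf $\cF$ is associated with $V$ and a representation $M$ of $G$, and let $u:g^*\cF\to f^*\cF$ be a morphism. A point of $\Gamma_V$ over $w$ identifies the stalks $\cF_{g(w)}$ and $\cF_{f(w)}$ with $M$. The trace of $u_w$ then defines a continuous function
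$$\tau_u:R\to\Qlb.$$
It need not be locally constant.

\begin{df}\label{dfw}
Let $\tau:R\to\Qlb$ be a locally constant function, factoring through $R(\Gamma,V/H)$. Choose an alteration $h:X'\to X$ such that $U'\subset X'$ comes from a normal crossing pair, together with a $U$-morphism $U'\to V/H$. The induced map $\Gamma'\to\Gamma_{V/H}$ makes $\tau$ a locally constant function on $\Gamma'$. We put
$$L(\gamma,\tau)=\frac1{\deg h}\,h_*L(\tau\cdot\gamma')\ \in CH_0(\Phi)\otimes\Qlb.$$
\end{df}

If $\tau$ vanishes on the interior elements, the open and closed part of $\Gamma'$ where $\tau\ne0$ has no fixed points. The same formula then defines a class $L^\infty(\gamma,\tau)\in CH_0(\Phi\setminus U)\otimes\Qlb$ lifting $L(\gamma,\tau)$.

\begin{lm}\label{lmw}
The classes $L(\gamma,\tau)$ and $L^\infty(\gamma,\tau)$ are independent of the choices and are compatible with proper push-forward of correspondences. For every alteration $h$, we have $h_*L(\gamma',\tau)=\deg h\cdot L(\gamma,\tau)$, and similarly for $L^\infty$.
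\end{lm}

\pf
Two $U$-morphisms from the connected scheme $U'$ to $V/H$ differ by an element of $G$, so they give the same function on $\Gamma'$. By Theorem \ref{thmA} and Lemma \ref{lmalt}, the classes do not change when $X'$ is replaced by a further alteration. By \cite{dJ}, any two alterations are dominated by one as in Definition \ref{dfw}. This proves the independence and the last assertion. The compatibility with push-forward follows from Proposition \ref{prdet}.
\qed

\subsection{The tame case}

In this subsection, $(X,D)$ is a connected projective normal crossing pair, and every $V/H$ is tamely ramified along $D$. The correspondence is $\Gamma=W$, with a smooth model $Z$ and a labelling $\varphi$.

Let $\sigma\subset J$ satisfy $c(\sigma)\ne0$. Put $K=\varphi(\sigma)$ and $r=|\sigma|$, and let $\Phi_\sigma\subset B_\sigma$ be the inverse image of $\Delta^{\log}_{D_K}$. Let $z\in\Phi_\sigma$ be a closed point and $x=f(z)=g(z)$. We write $Z_z$, $X_x$ for the henselizations, and $W_z$, $U_x$ for their parts over $W$ and $U$.

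Let $s_i$ be equations at $x$ of the divisors $D_i\ni x$. The function $v_i=f^*s_i/g^*s_i$ is regular on $Z_z$. If $i\in K$, it is an equation of $P_i$. Otherwise it has the value $1$ at $z$. For $n$ invertible in $k$, put
$$Z^\flat_n={\rm Spec}\ {\cal O}_{Z_z}[\nu_i\ (i\in K)]/(\nu_i^n-v_i\ (i\in K)).$$
For $i\notin K$, let $\nu_i\in{\cal O}_{Z_z}$ be the $n$-th root of $v_i$ with value $1$ at $z$.

The part $W_n^\flat$ of $Z^\flat_n$ over $W_z$ is a $\mu_n^K$-torsor over a connected scheme. For $\alpha\in\sigma$, the inertia group at $B_\alpha$ acts on it through the vector $(c_{i\alpha})_{i\in K}$. So $\pi_0(W_n^\flat)$ is a torsor under a quotient of $\mu_n^K$ whose order divides $c(\sigma)$. Therefore
$$N_z=\varprojlim_n\pi_0(W^\flat_n)$$
is a finite set, of order dividing $c(\sigma)$.

We define a map $N_z\to R$. Fix $H$. By Abhyankar's lemma, if $n$ is divisible by the prime-to-$p$ part of $[G:H]$, there is a $U$-morphism from the Kummer covering $U_x^{(n)}=U_x[s_i^{1/n}]$ to $V/H$. At a point $(w,\nu)$ of $W_n^\flat$, choose $n$-th roots $t_i$ of the $g^*s_i$. Then $(\nu_it_i)$ and $(t_i)$ are points of $U_x^{(n)}$ over $f(w)$ and $g(w)$, and they give a point of $W_{V/H}$. Another choice of the $t_i$, or of the morphism, changes this point by the diagonal action of $G$. We obtain a morphism $W_n^\flat\to W_{V/H}/G$, compatible with changes of $n$ and $H$, and hence a map $N_z\to R$.

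For any function $\tau$ on $R$, let $\tau_\sigma(z)$ be the mean of $\tau$ over $N_z$.

\begin{pr}\label{prtame}
The function $\tau_\sigma$ is independent of the equations $s_i$ and is locally constant on $\Phi_\sigma$. If $\tau$ is locally constant, we have
\begin{equation}
L([W],\tau)=\sum_{c(\sigma)\ne0}(-1)^{|\sigma|}\,c(\sigma)\ \tau_\sigma\cdot\lambda_{\varphi(\sigma)}[B_\sigma].
\label{eqtame}
\end{equation}
Here $\lambda_{\varphi(\sigma)}[B_\sigma]\in CH_0(\Phi_\sigma)$ is multiplied by $\tau_\sigma$ before being pushed forward. If $\tau$ vanishes on the interior elements, the same formula holds for $L^\infty$, with the components of $\Phi_\emptyset$ that meet $W$ omitted.
\end{pr}

\pf
On a finite subset of $R$, every function agrees with a locally constant one. So we may assume throughout that $\tau$ is locally constant and that $G$ is finite. Let $n$ be the prime-to-$p$ part of $|G|$.

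By Kawamata's covering construction \cite[3.19]{EV}, there are a connected normal crossing pair $(X',D')$ and a finite flat map $h:X'\to X$ with $h^*D_i=nD'_i$. By Abhyankar's lemma, the pull-back of $V$ extends to an \'etale covering of $X'$. Replacing $X'$ by a component of this covering, we may assume that there is a $U$-morphism $U'\to V$.

We mark the objects attached to $(X',D')$ with a prime. The ideal of $D_i\times D_i$ pulls back to that of $nE'_i$. So we have a map $Y'\to Y$, under which $P_i$ and $E_i$ pull back to $nP'_i$ and $nE'_i$. This map and its restrictions $Y'_K\to Y_K$ are finite maps between smooth schemes of the same dimension, and hence are flat.

The scheme $Z'=Z\times_YY'$ is a model of $W'=W\times_{U\times U}(U'\times U')$, and $(h\times h)^![W]=[W']$. Let $\zeta$ be the closure in $Z'$ of the cycle $\tau\cdot[W']$. On $Z'$ we have $P'_i=\frac1n\sum_\alpha c_{i\alpha}B_\alpha$. Using the corresponding splitting by $\Q$-Cartier divisors, we get, as in (\ref{eqsm}),
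\begin{equation}
L(\tau\cdot[W'])=\sum_{c(\sigma)\ne0}(-1)^{|\sigma|}\,n^{-|\sigma|}c(\sigma)\,\lambda'_{\varphi(\sigma)}(B_\sigma\cdot\zeta).
\label{eqcov}
\end{equation}
Since $Z'$ is finite over $Z$, the intersections $B_\sigma\cdot\zeta$ and $B_\sigma\cdot[Z']$ are proper, and we regard them as cycles.

Fix $\sigma$. The inverse image of $\Delta^{\log}_{D'_K}$ in $B_\sigma\times_YY'$ is $\Phi'_\sigma=\Phi_\sigma\times_{D_K}D'_K$. We claim that, near a closed point $z'\in\Phi'_\sigma$ over $z$,
\begin{equation}
B_\sigma\cdot\zeta=\tau_\sigma(z)\ B_\sigma\cdot[Z'].
\label{eqloc}
\end{equation}

Let $y'\in Y'$, $y\in Y$ and $x'\in X'$ be the images of $z'$. Choose equations $s'_i$ of $D'_i$ on $X'_{x'}$ with $s_i^{\prime n}=s_i$. Setting $\nu_i=pr_1^*s'_i/pr_2^*s'_i$ defines a map from $Y'_{y'}$ to the covering $Y_y[v_i^{1/n}\ (i\in K)]$. It is a finite map between regular local schemes of the same dimension, so it is flat. By base change, we get a finite flat map $Z'_{z'}\to Z^\flat_n$.

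For $i\notin K$, the function $f^*s'_i/g^*s'_i$ has the value $1$ at $z'$, so it is the root $\nu_i$ chosen above. Moreover, the given map $U'_{x'}\to V$ differs by an element of $G$ from the composite $U'_{x'}\to U_x^{(n)}\to V$ defined by the $s'_i$. Hence the function $\tau$ on $W'_{z'}$ is the pull-back of the function $\tau$ on $W_n^\flat$. Thus, on $Z'_{z'}$, the cycle $\zeta$ is the flat pull-back of the closure $\zeta^\flat$ of $\tau\cdot[W^\flat_n]$.

By the definition of the mean, the cycle $\eta=\zeta^\flat-\tau_\sigma(z)[Z^\flat_n]$ has push-forward $0$ on $Z_z$. By the projection formula, so has $B_\sigma\cdot\eta$. The functions $v_i$, $i\in K$, vanish on $B_\sigma$. So the inverse image of $B_\sigma$ in $Z_n^\flat$ is homeomorphic to $B_\sigma\times_ZZ_z$, which is irreducible. It follows that $B_\sigma\cdot\eta=0$. Pulling back to $Z'_{z'}$ gives (\ref{eqloc}).

The cycle $B_\sigma\cdot[Z']$ is non-zero near $z'$, and $\Phi'_\sigma\to\Phi_\sigma$ is finite, flat and surjective. So (\ref{eqloc}) proves the first assertion. It also gives $\lambda'_K(B_\sigma\cdot\zeta)=\tau_\sigma\cdot\lambda'_K(B_\sigma\cdot[Z'])$.

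The subscheme $Y_K\times_YY'$ of $Y'$ is defined by the $n$-th powers of the $2r$ equations of $Y'_K$. Its structure sheaf is thus a successive extension of $n^{2r}$ invertible modules on $Y'_K$, each flat over $Y_K$. So $B_\sigma\cdot[Z']$ is $n^{2r}$ times the pull-back of $[B_\sigma]$ by $Y'_K\to Y_K$. By the functoriality of Gysin maps, $\lambda'_K(B_\sigma\cdot[Z'])$ is $n^{2r}$ times the pull-back of $\lambda_K[B_\sigma]$ by $D'_K\to D_K$. The last map is finite flat of degree $n^{-r}\deg h$. Hence
$$h_*\lambda'_K(B_\sigma\cdot\zeta)=n^r\deg h\cdot\tau_\sigma\cdot\lambda_K[B_\sigma].$$
Substituting this in (\ref{eqcov}), we obtain (\ref{eqtame}).

Finally, suppose that $\tau$ vanishes on the interior elements. Then $\tau_\emptyset$ vanishes on the components of $\Phi_\emptyset$ that meet $W$. By (\ref{eqloc}), the support of $\zeta$ does not meet their inverse images in $\Phi'_\emptyset$. So the whole computation takes place over $\Phi\setminus U$.
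\qed

\subsection{The general case}

We return to arbitrary $U\subset X$, $\Gamma$ and $\gamma$. Let $V$ be a torsor under a profinite group $G$. If $p>0$, we assume that $G$ has an open subgroup of order prime to $p$. The monodromy group of a smooth $\Qlb$-sheaf has this property, since it has an open pro-$\ell$ subgroup.

By \cite{dJ}, there is an alteration $h:X'\to X$ such that $U'\subset X'$ comes from a projective normal crossing pair along which $V$ is tame. Indeed, it suffices that $U'$ map to the quotient of $V$ by such an open subgroup. Write $\gamma'=\sum_am_a[W_a]$ in $CH_d(\Gamma')_\Q$, where each $W_a$ is proper over $\Gamma'$ and has a smooth model. Choose labellings $\varphi_a$ of these models. We mark the objects of \S3.2 attached to $W_a$ with the index $a$.

\begin{thm}\label{thmB}
1. There is a unique family of classes $L_\rho(\gamma)\in CH_0(\Phi)_\Q$, $\rho\in R$, all but finitely many of which are $0$, such that
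\begin{equation}
L(\gamma,\tau)=\sum_{\rho\in R}\tau(\rho)\,L_\rho(\gamma)
\label{eqrho}
\end{equation}
for every locally constant function $\tau$. The same holds for $L^\infty$, with classes $L^\infty_\rho(\gamma)\in CH_0(\Phi\setminus U)_\Q$ indexed by the elements $\rho$ that are not interior.

2. Define $L(\gamma,\tau)$ for every function $\tau$ by {\rm(\ref{eqrho})}. Then, for any choices as above,
\begin{equation}
L(\gamma,\tau)=\frac1{\deg h}\sum_am_a\sum_{c_a(\sigma)\ne0}(-1)^{|\sigma|}\,c_a(\sigma)\ 
h_*\bigl(\tau_{a,\sigma}\cdot\lambda'_{\varphi_a(\sigma)}[B_{a,\sigma}]\bigr).
\label{eqgen}
\end{equation}
\end{thm}

\pf
For locally constant $\tau$, the formula (\ref{eqgen}) follows from Lemma \ref{lmw} and Proposition \ref{prtame}. Choose a closed point $z$ in each connected component of each $\Phi_{a,\sigma}$. For any $\tau$, the right hand side of (\ref{eqgen}) involves only the values of $\tau$ on the images of the finite sets $N_z$. So it has the form (\ref{eqrho}). This proves the existence in 1 and the assertion 2, and the case of $L^\infty$ is the same. The uniqueness holds because a locally constant function can take prescribed values on any finite subset of $R$.
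\qed

We extend $L^\infty(\gamma,\tau)$ in the same way to all functions vanishing on the interior elements. By Lemma \ref{lmw} applied to alterations of degree $1$, these classes are compatible with push-forward between compactifications of $U$.

For a smooth $\Qlb$-sheaf $\cF$ and a morphism $u:g^*\cF\to f^*\cF$, let $V$ be the connected torsor under the monodromy group of $\cF$. We put
$$L(\gamma,u)=L(\gamma,\tau_u)\in CH_0(\Phi)\otimes\Qlb.$$

\begin{thm}\label{thmC}
Let $U$ be a connected smooth scheme of dimension $d$, and let $X$ be any compactification of $U$. Let $(f,g):\Gamma\to U\times U$ be a morphism with $g$ proper, and let $\gamma\in CH_d(\Gamma)$. Let $\cF$ be a smooth $\Qlb$-sheaf on $U$ and $u:g^*\cF\to f^*\cF$ a morphism.

Then the local term of $(\gamma,u)$ on $j_!\cF$ at each connected component of $\Phi$ is the degree of $L(\gamma,u)$ on that component. In particular,
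$$\Tr\bigl((\gamma,u)^*:H^*_c(U,\cF)\bigr)=\deg L(\gamma,u).$$
\end{thm}

\pf
Let $\Lambda$ be the ring of integers in a finite extension of $\Q_\ell$ over which $\cF$ and $u$ are defined. Choose a smooth lattice $\cF_0$, corresponding to a $\Lambda[G]$-module $M_0$. After multiplying $u$ by a scalar, we may assume that it respects $\cF_0$.

Fix $m\ge1$, and choose $H$ acting trivially on $M_0/\ell^m$. Put $S=\pi_0(\Gamma_{V/H})$. Let $\cH$ be the smooth sheaf on $U\times U$ attached to the permutation representation $\Lambda[S]$ of $G\times G$. It has a tautological section $e$ over $\Gamma$, whose value on a component of $\Gamma_{V/H}$ is that component.

The reduction of $u$ modulo $\ell^m$ is a $G\times G$-equivariant map $S\to{\rm End}(M_0/\ell^m)$. It defines a morphism
$$\bar u:\cH\to{\cal H}om(pr_2^*\cF_0,pr_1^*\cF_0)/\ell^m$$
sending $e$ to $u$. In particular, $\tau_u$ modulo $\ell^m$ factors through $R(\Gamma,V/H)$. Lift it to a function $\tau_m:R(\Gamma,V/H)\to\Lambda$. Being invariant under the diagonal action, $\tau_m$ defines a morphism $\theta_m:\Delta^*\cH\to\Lambda$, whose reduction is $\Tr\circ\Delta^*\bar u$. By the functoriality of (\ref{eqLT}), we have
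\begin{equation}
\LT(\gamma,u)\equiv\LT([\gamma,e],\theta_m)\pmod{\ell^m}.
\label{eqcong}
\end{equation}

Now take an alteration $h$ as in Definition \ref{dfw}. The pull-back of $\cH$ to $U'\times U'$ is constant. So $h^*\theta_m$ extends from the diagonal to a morphism $(h\times h)^*\cH\to\Lambda$, and this morphism sends $e$ to the function $\tau_m$ on $\Gamma'$. By Lemma \ref{lmalt}, we obtain
$$\deg h\cdot\LT([\gamma,e],\theta_m)=h_*\LT([\gamma',\tau_m],{\rm id}).$$
The group $\Lambda^{\pi_0(\Phi)}$ is torsion free. So, by Theorem \ref{thmA}, the right hand side of (\ref{eqcong}) is the family of degrees of
$$L(\gamma,\tau_m)=\sum_\rho\tau_m(\rho)L_\rho(\gamma).$$
This sum runs over a finite set independent of $m$, and $\tau_m(\rho)$ tends to $\tau_u(\rho)$. Letting $m$ tend to infinity proves the theorem.
\qed

\begin{rmk}\rm
1. Let $\Gamma\subset U\times U$ be closed of dimension $d$, with $g$ proper. Then the theorem covers every cohomological correspondence $g^*\cF\to f^!\cF$. Indeed, by semi-purity such a correspondence amounts to a section of ${\cal H}om(g^*\cF,f^*\cF)$ on a smooth dense open subset of each $d$-dimensional component, and these sections extend to the normalization.

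2. The class $L(\gamma)$ of a normal crossing pair is integral. For a general $U$, our construction divides by the degree of an alteration, and we make no claim about integrality.
\end{rmk}

\subsection{Comparison with the Swan class}

Assume $p>0$. Let $\Gamma=\Delta$ be the diagonal of $U$, and let $u$ be the identity of $\cF$. Then $R$ is the set of conjugacy classes of $G$, its only interior element is $1$, and $\tau_u$ is the character $\chi$ of the monodromy representation.

We recall the definitions of \cite[\S4]{KS}. Let $\pi:V_1\to U$ be a connected Galois covering with finite group $G_1$. For $s\in G_1\setminus\{1\}$, the log Lefschetz class $(\Gamma_s,\Delta)^{\log}$ is a $0$-cycle class on the boundary of $V_1$. It is obtained by pulling the graph $\Gamma_s$ back to an alteration, intersecting with the log diagonal, pushing forward and dividing by the degree \cite[Theorem 3.2.3]{KS}. It is unchanged when $s$ is replaced by $s^{-1}$, as one sees by exchanging the factors. It vanishes unless the order of $s$ is a power of $p$ \cite[Proposition 3.4.3]{KS}.

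Suppose that $V_1$ trivializes a reduction $\bar M$ of $\cF$ modulo $\ell$. The naive Swan class \cite[Definitions 4.1.1, 4.2.2 and 4.2.6]{KS} is
$$\Sw'(\cF)=\frac1{|G_1|}\sum_s\bigl(\rk\cF-\Tr^{Br}(s:\bar M)\bigr)\,\pi_*(\Gamma_s,\Delta)^{\log},$$
where $s\ne1$ runs through the elements of $p$-power order and $\Tr^{Br}$ is the Brauer trace. The Swan class $\Sw(\cF)$ is obtained by replacing each Brauer trace by the mean of its conjugates over $\Q$. The two classes have the same degree \cite[Lemma 4.2.3]{KS}.

\begin{pr}\label{prSw}
We have $L^\infty([\Delta],\chi-\rk\cF)=-\Sw'(\cF)$ in $CH_0(X\setminus U)\otimes\Qlb$. Hence
$$L([\Delta],{\rm id}_\cF)=\rk\cF\cdot L([\Delta],{\rm id}_{\Qlb})-\Sw'(\cF),$$
and Theorem \ref{thmC} for the identity correspondence gives {\rm(\ref{eqGOS})}.
\end{pr}

\pf
We may assume that $X\setminus U$ is the support of a Cartier divisor. Let $V_1=V/H$ and $G_1=G/H$, and take an alteration as in Definition \ref{dfw}. Then $\Gamma'=U'\times_UU'$, and its closure in $Y'$ satisfies (\ref{eqhyp}) by \cite[Proposition 1.1.6]{KS}. So only the term $K=\emptyset$ remains in (\ref{eqLlog}). The components of $\Delta_{V_1}$ are the graphs $\Gamma_s$. Thus, for a central function $\tau$ on $G_1$ with $\tau(1)=0$, we have
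\begin{equation}
L^\infty([\Delta],\tau)=\frac1{|G_1|}\sum_{s\ne1}\tau(s)\,\pi_*(\Gamma_s,\Delta)^{\log}.
\label{eqSw}
\end{equation}

Let $H$ be small enough that $1$ and the finitely many $\rho$ with $L^\infty_\rho([\Delta])\ne0$ have distinct images in $R(\Delta,V_1)$. Then (\ref{eqSw}) shows that the image of each such $\rho$ has $p$-power order. So an element of $\rho$ generates a pro-$p$ subgroup of $G$. This subgroup is finite, because $G$ has an open pro-$\ell$ subgroup. Hence $\chi(\rho)$ equals the Brauer trace of $\rho$ on $\bar M$.

We may therefore replace $\chi-\rk\cF$ by the function on $G_1$ equal to $\Tr^{Br}(s:\bar M)-\rk\cF$ on the elements of $p$-power order and to $0$ elsewhere. The assertion now follows from (\ref{eqSw}).
\qed

\end{document}
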